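\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Exact controllability with analytic potentials]{Exact controllability of bilinear Schr\"odinger equations with analytic potentials, despite the Ball--Marsden--Slemrod obstruction, thanks to Gevrey controls}
\author{Claude}
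\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger equations driven by finitely many analytic potentials: a uniform field on the sphere $\Sp^d$, or trigonometric potentials on the torus $\T^d$. By the Ball--Marsden--Slemrod theorem, these systems are exactly controllable in no Sobolev space, and the known positive results are approximate.

We prove that, in every dimension, any normalized finite combination of eigenstates can nevertheless be steered \emph{exactly} to any other, in finite time, by an arbitrarily small smooth control. More generally, every unitary transformation of finitely many levels can be realized without leakage. On the torus, we find the necessary and sufficient condition on the potentials. For the planar rotor, we identify the whole set reachable from an eigenstate by Gevrey controls of any order in $(1,2)$. For these systems, this answers a question raised by Boscain, Chambrion and Sigalotti in 2013.

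The proof rests on a linear test which tolerates coupling coefficients decaying almost exponentially in the energy. We apply it around a small static field, where all the lost directions reappear, and we conclude with resonant pulses and Brouwer's theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the control systems}
Our first system is posed on the unit sphere $\Sp^d\subset\R^{d+1}$, $d\ge2$:
\begin{equation}\label{sphere}
i\partial_t\psi=-\Delta\psi-(u(t)\cdot x)\,\psi,\qquad u(t)\in\R^{d+1}.
\end{equation}
For $d=2$, this is the standard model of a rotating linear molecule in an electric field. The second one is posed on $\T^d=\R^d/2\pi\Z^d$, $d\ge1$, and depends on a finite set $\KK\subset\Z^d\setminus\{0\}$:
\begin{equation}\label{torus}
i\partial_t\psi=-\Delta\psi-\sum_{\xi\in\KK}\big(u_\xi(t)\cos(\xi\cdot x)+\tilde u_\xi(t)\sin(\xi\cdot x)\big)\psi .
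\end{equation}
For $d=1$ and $\KK=\{1\}$, it is the planar rotor. The third one is the equation studied by Bournissou in \cite{Bo22}, rescaled to $(0,\pi)$:
\begin{equation}\label{well}
i\partial_t\psi=-\partial_x^2\psi-u(t)\mu(x)\psi,\qquad \psi(t,0)=\psi(t,\pi)=0 .
\end{equation}
All controls are real. In each case, $U_u(T)$ denotes the unitary propagator from time $0$ to time $T$. For \eqref{sphere} and \eqref{torus}, $\PP$ is the space of finite combinations of eigenfunctions of $\Delta$, that is, of polynomials on $\Sp^d$ or trigonometric polynomials on $\T^d$.

\subsection{Functional settings}
Most of the work is done on the scalar-input system
\begin{equation}\label{abs}
i\psi'=A\psi-u(t)B\psi
\end{equation}
in a Hilbert space $\HH$ with orthonormal basis $(\varphi_k)_{k\in\Lambda}$. Here $A$ is self-adjoint, $A\varphi_k=\lambda_k\varphi_k$ with $\lambda_k\to+\infty$, and $B$ is bounded and self-adjoint, with a real matrix. We write $A_\gamma:=A-\gamma B$. For $F\subset\Lambda$ finite, $P_F$ is the orthogonal projection on $E_F:=\operatorname{Span}(\varphi_k;\ k\in F)$. If a bar denotes conjugation of the coordinates, then
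\begin{equation}\label{reverse}
U_u(T)\psi_0=\psi_f\quad\Longrightarrow\quad U_{u(T-\cdot)}(T)\overline{\psi_f}=\overline{\psi_0}.
\end{equation}

Fix a Gevrey order $\sigma>1$. For $a>0$, a smooth function $f$ on $\R$ (scalar or vector valued) and $\psi\in\HH$, set
\[
[f]_a(t):=\sum_{n\ge0}\frac{a^n}{n!^\sigma}\|f^{(n)}(t)\|,\qquad
|f|_a:=\int_\R[f]_a,\qquad
\|\psi\|_{a,A}:=\sum_{n\ge0}\frac{a^n}{n!^\sigma}\|A^n\psi\|.
\]
We write $\|\psi\|_a$ when the operator is clear. This norm defines a Banach space $G_a^\sigma(A)$, and $G^\sigma(A):=\bigcup_{a>0}G_a^\sigma(A)$. For $A=-\partial_x^2$, on $\T$ or with Dirichlet conditions, $G^\sigma(A)$ is the space
\[
G^\sigma:=\big\{\psi;\ \exists\, c,C>0,\ \forall k,\ |\la\psi,\varphi_k\ra|\le Ce^{-c|k|^{2/\sigma}}\big\}
\]
(see Lemma \ref{lem:elem}). A \emph{Gevrey control on $[0,T]$} is a smooth control which vanishes outside $[0,T]$ and satisfies $|u|_a<\infty$ for some $a>0$. The letters $c,C$ denote positive constants which may change from line to line.

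\subsection{Assumptions on the potentials}
For \eqref{torus}, we use the following condition. It is the saturation condition of Duca and Nersesyan \cite{DN}.

\smallskip\noindent(H$_{\rm sat}$) The set $\KK$ generates the group $\Z^d$, and it is not the union of two nonempty, mutually orthogonal subsets.

\smallskip
For \eqref{abs} with $\Lambda=\N^*$, and for an exponent $\theta\in(0,1)$, we consider three conditions.

\smallskip\noindent(H$_{\rm spec}$) One has $\lambda_{k+1}-\lambda_k\ge ck^{-C}$ for all $k$, and $\lambda_k\ge ck^{1/\theta}$ for large $k$.

\smallskip\noindent(H$_{\rm lin}$) One has $|\la B\varphi_1,\varphi_k\ra|\ge c\exp(-C|\lambda_k|^\theta)$ for all $k\ge2$.

\smallskip\noindent(H$_{\rm res}$) For each $k\ge2$, there is $j<k$ with $\la B\varphi_j,\varphi_k\ra\ne0$ such that every other pair $(j',k')$ with $\lambda_{k'}-\lambda_{j'}=\lambda_k-\lambda_j$ satisfies $k'<k$ and $j\notin\{j',k'\}$.

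\begin{rem}
For \eqref{well}, the linear tests of \cite{BL10,Bo23} require $\la\mu\varphi_1,\varphi_k\ra$ to behave like a fixed negative power of $k$. Condition (H$_{\rm lin}$) only asks for a lower bound $c\exp(-k^\alpha)$ with some $\alpha<2$, and $\mu$ need only be bounded. Appendix \ref{app} shows that the three conditions hold for $\mu_0+se^{\cos x}$, for every bounded $\mu_0$ and almost every $s\in\R$.
\end{rem}

\subsection{Main results}
The source of this work is \cite{Bo22}, where a direction lost by the linearization of \eqref{well} is recovered thanks to a cubic term. The other directions are handled there by the linear test, which works because $\mu$ fails to be compatible with the boundary conditions at some order.

For \eqref{sphere}, \eqref{torus}, and \eqref{well} with $\mu=\cos x$, nothing of this kind is available. The linearized system around an eigenstate reaches only finitely many directions, and so does the power series expansion truncated at any order. Moreover, the control operators are bounded on every Sobolev space associated with the drift. Hence the reachable set has empty interior in each of them \cite{BMS82,BCC20}. Boscain, Chambrion and Sigalotti observed that this does not forbid exact transfers between eigenstates. The first of their open questions \cite[Question 1]{BCS13} asks, for such systems, for one explicit state which is reachable from the ground state and not collinear with it.

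\begin{defi}\label{def}
A system is \emph{exactly controllable on a subspace $\mathcal V$} if the following holds. For all finite orthonormal families $(\psi_0^p)_{1\le p\le n}$ and $(\psi_f^p)_{1\le p\le n}$ in $\mathcal V$, all $r\in\N$ and all $\eta>0$, there are $T>0$ and a Gevrey control $u$ on $[0,T]$ such that $\|u\|_{C^r}<\eta$ and
\[
U_u(T)\psi_0^p=\psi_f^p,\qquad p=1,\dots,n.
\]
\end{defi}

\begin{thm}\label{thm:main}
Let $\sigma\in(1,2)$.
\begin{enumerate}
\item[(i)] For every $d\ge2$, system \eqref{sphere} is exactly controllable on $\PP$.
\item[(ii)] For every $d\ge1$, system \eqref{torus} is exactly controllable on $\PP$ if and only if {\rm(H$_{\rm sat}$)} holds.
\end{enumerate}
\end{thm}

Thus any eigenstate can be sent exactly to any other. Every unitary operator on the span of finitely many eigenstates is the restriction of a propagator, phases included. In dimension one, we determine the reachable set completely within the class of Gevrey controls.

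\begin{thm}\label{thm:1d}
Let $\sigma\in(1,2)$. Consider the planar rotor, or \eqref{well} with $\mu=\cos x$. Then the system is exactly controllable on $G^\sigma$. Moreover, the set of states reachable from any given eigenstate by Gevrey controls of order $\sigma$ is exactly $\{\psi\in G^\sigma;\ \|\psi\|_{L^2}=1\}$.
\end{thm}

On $\T$, the union of the spaces $G^\sigma$ for $\sigma<2$ consists of all periodic entire functions of finite order. Our last statement shows that the phenomenon does not depend on explicit formulas.

\begin{thm}\label{thm:lin}
Assume {\rm(H$_{\rm spec}$)} and {\rm(H$_{\rm lin}$)}, and let $\sigma\in(1,1/\theta)$.
\begin{enumerate}
\item[(i)] For all $a,T,\eta>0$, there is $\delta>0$ with the following property. If $\psi_0,\psi_f$ are unit vectors with $\|\psi_0-\varphi_1\|_a<\delta$ and $\|\psi_f-\varphi_1\|_a<\delta$, then there is a Gevrey control $u$ on $[0,T]$ such that $|u|_{a/2}<\eta$ and $U_u(T)\psi_0\in e^{i\R}\psi_f$.
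\item[(ii)] If {\rm(H$_{\rm res}$)} also holds, then for all unit vectors $\psi_0,\psi_f\in G^\sigma(A)$, there are $T>0$ and a Gevrey control $u$ on $[0,T]$ such that $U_u(T)\psi_0\in e^{i\R}\psi_f$.
\end{enumerate}
\end{thm}

\begin{rem}
In the global statements, the time is finite but is not estimated. It has to be large when the controls are small. We do not decide whether large controls achieve the same transfers in small time. For $d\ge2$, we do not go beyond finite combinations of eigenstates.
\end{rem}

The proofs follow four ideas.
\begin{itemize}
\item Once a Gevrey control is switched off, the coordinate at energy $\lambda$ is $O(e^{-c\lambda^{1/\sigma}})$, whatever the bounded operator $B$. The state may be much less regular at intermediate times. Since $B$ need not preserve $G_a^\sigma(A)$, there is no conflict with \cite{BMS82}.
\item This decay absorbs a division by couplings of size $e^{-C\lambda^\theta}$. A Newton scheme on successive time intervals then cancels all the high-energy coordinates exactly.
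\item Under a small static field, the $k$-th level of the rotor is coupled to the low levels with strength at least $e^{-Ck\log^2k}$. As $\lambda_k\sim k^2$, this is enough when $\sigma<2$. Finitely many coordinates remain, and they are adjusted by Brouwer's theorem.
\item A field of fixed direction splits \eqref{sphere} and \eqref{torus} into one-dimensional systems. A polynomial meets finitely many of them, and we control these simultaneously. The outcome is again \emph{exactly} a polynomial, so the direction can be changed and the argument repeated.
\end{itemize}

Section \ref{sec:gevrey} contains the Gevrey estimates and Section \ref{sec:leak} the Newton scheme. Resonant pulses are studied in Section \ref{sec:pulses}, which ends with the proof of Theorem \ref{thm:lin}. Section \ref{sec:ladder} treats finite families of tridiagonal systems. Theorems \ref{thm:main} and \ref{thm:1d} are deduced in Section \ref{sec:final}.

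\subsection{State of the art}\mbox{}

\smallskip\noindent\textbf{Exact controllability results.}
The obstruction of \cite{BMS82} was adapted to quantum systems in \cite{T00} and extended in \cite{BCC20}. Beauchard \cite{B05}, and then Beauchard and Laurent \cite{BL10}, avoided it for \eqref{well} by working in a Sobolev space that $\mu$ does not preserve. Global and simultaneous versions are in \cite{N10,MN15}. Directions lost at the linear level are recovered in small time by a cubic term in \cite{Bo22} and by a quadratic term in \cite{BMP25}.

On the circle, the results of \cite{BD25,BDR26,N26} rely on singular control potentials. The last two papers prove exact controllability in small time, also for nonlinear equations, by adding two such potentials to $1,\cos x,\sin x$. In higher dimension, exact results are known in infinite time \cite{NN12}, or with controls that also depend on $x$ \cite{P16}. Exact transfers between finite superpositions are proved in \cite{BBR10} for models in which each control acts on a direct sum of finite-dimensional blocks, as happens after a rotating wave approximation. We know of no earlier exact transfer between distinct energy levels of \eqref{sphere} or \eqref{torus}.

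\smallskip\noindent\textbf{Approximate controllability results.}
The planar rotor is treated in \cite{BCCS12} and the rotor on $\Sp^2$ in \cite{BCS14}. Approximate controllability in Sobolev norms is obtained in \cite{BCC13}. Small-time results are proved in \cite{DN,BP} on tori and in \cite{Pa26} on homogeneous spaces.

\smallskip\noindent\textbf{Origin of the tools.}
The gain of regularity at the final time, for controls vanishing at both ends, appears in Sobolev scales in \cite{BL10,Bo23}. Its Gevrey version is close to the adiabatic estimates of Nenciu \cite{Ne93}. Quadratic iteration on shrinking time intervals was used for bilinear parabolic equations in \cite{ACU22}; see also \cite{M26}. The moment problem is solved in the manner of \cite{FR71}. Linearizing around a static field reached quasi-statically is an instance of Coron's return method \cite{C07}, already used in \cite{B05}. Resonant averaging comes from \cite{BCCS12,C12,BCS14}, and its combination with interpolation from \cite{BCC13}. Following a continuous controllability result in projection by Brouwer's theorem is the strategy of \cite{Bo22}.

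\section{Gevrey estimates on the solution and on its expansion}\label{sec:gevrey}

\subsection{Elementary properties}
Set $w_a(\lambda):=\sum_{n\ge0}(a|\lambda|)^n/n!^\sigma$, so that $[e^{i\lambda t}]_a=w_a(\lambda)$ and $\|\varphi_k\|_a=w_a(\lambda_k)$.

\begin{lem}\label{lem:elem}
\begin{enumerate}
\item[(a)] One has $[fg]_a\le[f]_a[g]_a$, $w_a(\lambda+\lambda')\le w_a(\lambda)w_a(\lambda')$ and $w_a(\lambda_k)|\la\psi,\varphi_k\ra|\le\|\psi\|_a$.
\item[(b)] One has $c\,(1+a|\lambda|)^{-1}e^{\sigma(a|\lambda|)^{1/\sigma}}\le w_a(\lambda)\le e^{\sigma(a|\lambda|)^{1/\sigma}}$, with $c=c(\sigma)$.
\item[(c)] A sequence which is bounded in $G^\sigma_{2a}(A)$ and tends to $0$ in $\HH$ tends to $0$ in $G_a^\sigma(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (a) follows from the Leibniz formula and $\binom nj\le\binom nj^\sigma$. The second is a special case, and the third is clear. For (b), write $w_a(\lambda)=\sum(y^n/n!)^\sigma$ with $y=(a|\lambda|)^{1/\sigma}$. This is at most $(\sum y^n/n!)^\sigma$. The lower bound follows from Stirling's formula applied to the term $n=\lfloor y\rfloor$. For (c), use $\|A^n\psi\|^2\le\|\psi\|\|A^{2n}\psi\|$ and dominated convergence.
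\end{proof}

We fix $\sigma_0\in(1,\sigma)$ and a Gevrey bump function $\chi\in C_c^\infty(0,1)$ with
\[
\chi\ge0,\qquad\int\chi=1,\qquad\|\chi^{(n)}\|_{L^1}\le C^nn!^{\sigma_0}.
\]
In particular, $|\chi|_a<\infty$ for every $a$.

\subsection{Regularity of the end-point}

\begin{prop}\label{prop:propag}
Let $u\in C^\infty(\R,\R)$ be equal to $\gamma_-$ on $(-\infty,0]$ and to $\gamma_+$ on $[T,\infty)$. Then, for all $\psi_0\in G_a^\sigma(A_{\gamma_-})$,
\[
\|U_u(T)\psi_0\|_{a,A_{\gamma_+}}\le\exp\Big(\|B\|\sum_{n\ge1}\frac{a^n}{n!^\sigma}\|u^{(n)}\|_{L^1}\Big)\|\psi_0\|_{a,A_{\gamma_-}}.
\]
\end{prop}

\begin{proof}
Let $\psi$ be the solution on $\R$ with $\psi(0)=\psi_0$. For $|s|<1$, the function $\psi(\cdot+s)$ is the solution with control $u(\cdot+s)$ which equals $e^{-i(s-1)A_{\gamma_-}}\psi_0$ at time $-1$. These data are smooth functions of $s$ with values in $L^1_{\rm loc}\times\HH$. The solution depends analytically on the data, as one sees by iterating the Duhamel formula. Hence $\psi\in C^\infty(\R,\HH)$. Differentiating in $s$, we find that $\psi^{(n)}$ is a mild solution of
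\[
i\partial_t\psi^{(n)}=(A-uB)\psi^{(n)}-\sum_{j=1}^n\binom nju^{(j)}B\psi^{(n-j)}.
\]
Since the propagator is unitary,
\[
\|\psi^{(n)}(t)\|\le\|A_{\gamma_-}^n\psi_0\|+\|B\|\int_0^t\sum_{j=1}^n\binom nj|u^{(j)}|\,\|\psi^{(n-j)}\|.
\]
Multiply by $a^n/n!^\sigma$, sum over $n\le N$, apply Gronwall's lemma and let $N\to\infty$. This bounds $[\psi]_a(T)$ by the announced quantity. Finally, $\psi(t)=e^{-i(t-T)A_{\gamma_+}}\psi(T)$ for $t\ge T$. By Stone's theorem, $[\psi]_a(T)=\|\psi(T)\|_{a,A_{\gamma_+}}$.
\end{proof}

The same proof applies when $uB$ is replaced by a finite sum $\sum u_pB_p$.

\subsection{Estimates on the expansion}
For a control $v$ supported in $[0,T]$, set $S(v):=e^{iTA}U_v(T)$. This operator does not change if $T$ is increased. It satisfies $\|S(v)-S(\tilde v)\|\le\|B\|\|v-\tilde v\|_{L^1}$. If the support of $v$ precedes that of $\tilde v$, then $S(v+\tilde v)=S(\tilde v)S(v)$. Let $S(v)=1+\sum_{p\ge1}S_p(v)$ be its expansion in homogeneous terms. With $\hat v(\omega):=\int v(t)e^{i\omega t}dt$,
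\begin{equation}\label{S1}
\la S_1(v)\varphi_j,\varphi_k\ra=i\la B\varphi_j,\varphi_k\ra\,\hat v(\lambda_k-\lambda_j).
\end{equation}

\begin{prop}\label{prop:dyson}
One has $\|S_p(v)\psi\|_a\le\frac1{p!}(\|B\|\,|v|_a)^p\|\psi\|_a$. In particular, $(v,\psi)\mapsto S(v)\psi$ is continuous for the norms $|\cdot|_a$ and $\|\cdot\|_a$.
\end{prop}

\begin{proof}
Set $\zeta_0(t):=e^{-itA}\psi$ and $\zeta_p(t):=i\int_0^\infty e^{-isA}(vB\zeta_{p-1})(t-s)\,ds$. Then $\zeta_p(t)=e^{-itA}S_p(v)\psi$ for $t\ge T$. Differentiating under the integral gives
\[
[\zeta_p]_a(t)\le\|B\|\int_{-\infty}^t[v]_a[\zeta_{p-1}]_a .
\]
Since $[\zeta_0]_a=\|\psi\|_a$, the estimate follows by induction. Thus $S(v)\psi$ is a locally uniformly convergent series of bounded homogeneous polynomials, and it is continuous.
\end{proof}

\section{Method of `leakage removal'}\label{sec:leak}

This section proves an exact controllability result in projection on the high energies, for several states at once.

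\subsection{Main result}
Assume that $\Lambda$ is split into finitely many subsets, called \emph{sectors}, such that $\la B\varphi_j,\varphi_k\ra=0$ when $j$ and $k$ lie in different sectors. A vector \emph{lies in} a sector if its other coordinates vanish. This property is preserved by \eqref{abs}.

Fix finite sets $I\subset F\subset\Lambda$ and write $R:=1-P_F$. A \emph{transition} is a pair $(j,k)$ in a common sector with $j\in F$ and $k\notin F$. Its frequency is $\omega_{jk}:=\lambda_k-\lambda_j$. It is \emph{marked} if $j\in I$.

An \emph{$I$-frame} is an orthonormal family $\Psi=(\psi_j)_{j\in I}$ such that $\psi_j$ lies in the sector of $j$. We identify it with an isometry $\C^I\to\HH$, and we set $\|\Psi\|_a:=\sum_j\|\psi_j\|_a$. The matrix $M(\Psi):=(\la\psi_{j'},\varphi_j\ra)_{j,j'\in I}$ is block diagonal with respect to the sectors.

\begin{thm}\label{thm:leak}
Let $\theta\in(0,1/\sigma)$, and assume the following.
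\begin{itemize}
\item[$(A_1)$] One has $\#\{k;\ \lambda_k\le r\}\le Cr^\theta$ for $r\ge1$, and every transition has a positive frequency.
\item[$(A_2)$] Every marked transition satisfies $|\la B\varphi_j,\varphi_k\ra|\ge c\exp(-C|\lambda_k|^\theta)$.
\item[$(A_3)$] If $(j,k)$ is marked and $(j',k')$ is another transition, then $|\omega_{jk}-\omega_{j'k'}|\ge c(1+|\lambda_k|)^{-C}$.
\end{itemize}
Then, for all $a,T>0$, there are $\delta,C>0$ with the following property. To every $I$-frame $\Psi$ with $\|M(\Psi)^{-1}\|\le2$ and $\|R\Psi\|_a\le\delta$, one can associate a Gevrey control $v$ on $[0,T]$ such that
\[
R\,U_v(T)\Psi=0,\qquad|v|_{a/2}\le C\|R\Psi\|_a .
\]
The map $\Psi\mapsto v$ is continuous for the norms $\|\cdot\|_a$ and $|\cdot|_{a/2}$.
\end{thm}

\subsection{A moment problem}
Let $\Omega$ be the set of all numbers $\pm\omega_{jk}$, where $(j,k)$ is a transition. By $(A_1)$, it is bounded away from $0$ and has $O(r^\theta)$ points in $[-r,r]$. Fix $\theta'\in(\theta,1/\sigma)$.

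\begin{lem}\label{lem:moment}
Let $\omega$ be the frequency of a marked transition, and let $J$ be an interval of length $\tau\le1$. There is $q_\omega\in C_c^\infty(J,\C)$ such that $\hat q_\omega(\omega)=1$, $\hat q_\omega=0$ on $\Omega\setminus\{\omega\}$, and
\[
|q_\omega|_{a'}\le w_{a'}(\omega)\exp\big(C\omega^{\theta'}+C\tau^{-C}\big)\qquad\text{for all }a'\in(0,a].
\]
The constant $C$ does not depend on $\omega$, $J$ or $a'$.
\end{lem}

\begin{proof}
Consider the entire function
\[
Q(z):=\prod_{\omega'\in\Omega\setminus\{\omega\}}\Big(1-\frac z{\omega'-\omega}\Big)=\sum_{n\ge0}c_nz^n .
\]
At most $C\omega^\theta$ factors have $|\omega'|\le2\omega$. By $(A_3)$, each of them is bounded by $C(1+|z|)\omega^C$. The product of the other factors is bounded by $\prod_{\Omega}(1+2|z|/|\omega'|)\le\exp(C|z|^\theta)$. Hence $|Q(z)|\le\exp(C\omega^{\theta'}+C|z|^{\theta'})$. Cauchy's inequality on $|z|=n^{1/\theta'}$ gives
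\[
|c_n|\le e^{C\omega^{\theta'}}C^nn!^{-\sigma}.
\]
Let $\chi_J$ be $\chi$ rescaled to $J$, with integral $1$. Then $\|\chi_J^{(n+p)}\|_{L^1}\le(C/\tau)^{n+p}(n!\,p!)^{\sigma_0}$. The function $g:=\sum_nc_n(i\partial_t)^n\chi_J$ therefore satisfies
\[
|g|_a\le e^{C\omega^{\theta'}}\Big(\sum_{n\ge0}(C/\tau)^nn!^{\sigma_0-\sigma}\Big)^2\le\exp\big(C\omega^{\theta'}+C\tau^{-1/(\sigma-\sigma_0)}\big).
\]
Take $q_\omega:=e^{-i\omega t}g$. Then $\hat q_\omega(\omega')=Q(\omega'-\omega)\hat\chi_J(\omega'-\omega)$, and Lemma \ref{lem:elem}(a) gives the bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:leak}}
We may assume $T\le1$. For $n\ge0$, set
\[
a_n:=\frac a2\Big(1+\frac1{n+1}\Big),\qquad J_n:=\Big(\frac{nT}{n+1},\frac{(n+1)T}{n+2}\Big).
\]
We build controls $v_n$ supported in $J_n$, and frames $\Psi_0:=\Psi$, $\Psi_{n+1}:=S(v_n)\Psi_n$. Write $\eps_n:=\|R\Psi_n\|_{a_n}$.

\smallskip\noindent\emph{Step 1: The linear correction.} Assume that $\eps_n<\infty$ and $\|M(\Psi_n)^{-1}\|\le4$. Let $(Z_j)_{j\in I}$ be the columns of $Z:=-R\Psi_nM(\Psi_n)^{-1}$. The vector $Z_j$ lies in the sector of $j$, and $|\la Z_j,\varphi_k\ra|\le4\eps_n/w_{a_n}(\lambda_k)$. With the functions of Lemma \ref{lem:moment} for $J=J_n$, define
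\[
v_n:=2\operatorname{Re}\sum_{(j,k)\text{ marked}}\frac{\la Z_j,\varphi_k\ra}{i\la B\varphi_j,\varphi_k\ra}\,q_{\omega_{jk}} .
\]
Lemma \ref{lem:elem} gives
\[
\frac{w_{a_{n+1}}(\omega_{jk})}{w_{a_n}(\lambda_k)}\le C(1+|\lambda_k|)\exp\big(-c(n+1)^{-2}|\lambda_k|^{1/\sigma}\big).
\]
Using $(A_2)$ and Lemma \ref{lem:moment}, we get
\[
|v_n|_{a_{n+1}}\le\eps_ne^{C(n+1)^C}\sum_{k}(1+|\lambda_k|)\exp\big(C|\lambda_k|^{\theta'}-c(n+1)^{-2}|\lambda_k|^{1/\sigma}\big).
\]
Since $\theta'<1/\sigma$, Young's inequality bounds the last exponent by $C(n+1)^C-|\lambda_k|^{\theta'}$. By $(A_1)$,
\begin{equation}\label{cost}
|v_n|_{a_{n+1}}\le K_n\eps_n,\qquad K_n:=\exp\big(C(n+1)^C\big).
\end{equation}
By $(A_3)$, a marked transition shares its frequency with no other transition. Hence \eqref{S1} shows that $RS_1(v_n)\varphi_j$ equals $Z_j$ for $j\in I$, and $0$ for $j\in F\setminus I$. Therefore
\begin{equation}\label{cancel}
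RS_1(v_n)P_F\Psi_n=ZM(\Psi_n)=-R\Psi_n .
\end{equation}

\smallskip\noindent\emph{Step 2: Quadratic convergence.} By \eqref{cancel},
\[
R\Psi_{n+1}=RS_1(v_n)R\Psi_n+\sum_{p\ge2}RS_p(v_n)\Psi_n .
\]
As $F$ is finite, $\|\Psi_n\|_{a_n}\le C+\eps_n$. If $K_n\eps_n\le1$, Proposition \ref{prop:dyson} and \eqref{cost} give $\eps_{n+1}\le CK_n^2\eps_n^2$. After enlarging the constant in $K_n$, this reads $\eps_{n+1}\le K_n^3\eps_n^2$.

The products $\kappa_n:=\prod_{m<n}K_m^{3/2^{m+1}}$ increase to a finite limit $\kappa$. As long as the construction goes on, induction yields
\[
\eps_n\le(\kappa_n\eps_0)^{2^n},\qquad K_n\eps_n\le(\kappa\eps_0)^{2^n},\qquad\|\Psi_{n+1}-\Psi_n\|\le\|B\|(\kappa\eps_0)^{2^n},
\]
the last norm being the operator norm. If $\delta$ is small, the conditions $K_n\eps_n\le1$ and $\|M(\Psi_n)^{-1}\|\le4$ thus persist for all $n$.

\smallskip\noindent\emph{Step 3: Conclusion.} The series $v:=\sum v_n$ converges for $|\cdot|_{a/2}$, uniformly in $\Psi$, and $|v|_{a/2}\le C\eps_0$. In particular, $v$ is smooth on $\R$. We have $S(v)\Psi=\lim\Psi_n$, so $RS(v)\Psi=0$ and $RU_v(T)\Psi=0$. Finally, $v_n$ is a bounded $\R$-linear function of $Z$. By induction and Proposition \ref{prop:dyson}, $\Psi_n$ and $v_n$ depend continuously on $\Psi$, for $\|\cdot\|_{a_n}$ and $|\cdot|_{a_{n+1}}$ respectively. Hence $v$ depends continuously on $\Psi$.\qed

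\section{Approximate motions by resonant pulses}\label{sec:pulses}

\subsection{Averaging in Gevrey norms}
For $\omega>0$, let $B_\omega$ be obtained from $B$ by keeping only the entries $\la B\varphi_j,\varphi_k\ra$ with $\lambda_k-\lambda_j=\omega$. It sends distinct eigenspaces of $A$ into orthogonal subspaces, so $\|B_\omega\|\le\|B\|$. For $z\in\C$, set
\[
X(\omega,z):=i(zB_\omega+\bar zB_\omega^*).
\]

\begin{prop}\label{prop:avg}
Let $\omega_1,\dots,\omega_m>0$ and $\psi\in G_{2a}^\sigma(A)$. For $z\in\C^m$ and $T\ge1$, set
\[
h:=e^{X(\omega_m,z_m)}\cdots e^{X(\omega_1,z_1)},\qquad u_T(t):=\frac2T\sum_{p=1}^m\chi\Big(\frac tT-p+1\Big)\operatorname{Re}(z_pe^{-i\omega_pt}).
\]
As $T\to\infty$, one has $\|S(u_T)\psi-h\psi\|_a\to0$ and $\|u_T\|_{C^r}\to0$ for each $r$, uniformly for bounded $z$.
\end{prop}

\begin{proof}
The second claim is clear. Set $B(t):=e^{itA}Be^{-itA}$ and $V(t):=e^{itA}U_{u_T}(t)$, so that $V'=iu_TB(t)V$. Let
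\[
X_T(t):=\frac1T\sum_{p=1}^m\chi\Big(\frac tT-p+1\Big)X(\omega_p,z_p),\qquad D(t):=\int_0^t\big(iu_T(s)B(s)-X_T(s)\big)ds .
\]
The operators $D(t)$ are uniformly bounded. The entry $\la D(t)\varphi_j,\varphi_k\ra$ is $\la B\varphi_j,\varphi_k\ra$ times a combination, with bounded coefficients, of at most $2m$ integrals
\[
\frac1T\int_0^t\chi\Big(\frac sT-p+1\Big)e^{i\alpha s}ds,\qquad\alpha=\lambda_k-\lambda_j\pm\omega_p\ne0 .
\]
Each integral is at most $\min(1,C/(|\alpha|T))$ in modulus. By dominated convergence in $k$, $\sup_t\|D(t)\varphi_j\|\to0$. Hence $\sup_t\|D(t)\zeta\|\to0$, uniformly for $\zeta$ in a compact subset of $\HH$.

Let $\zeta(t)$ solve $\zeta'=X_T\zeta$ with $\zeta(0)=\psi$, so that $\zeta(mT)=h\psi$. The vectors $\zeta(t)$ and $X(\omega_p,z_p)\zeta(t)$ stay in a compact set independent of $T$. Moreover,
\[
\frac d{dt}\big(V^*(1+D)\zeta\big)=V^*\big(-iu_TB(t)D\zeta+DX_T\zeta\big).
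\]
Since $\|u_T\|_{L^1}$ is bounded, the integral of the right-hand side over $[0,mT]$ tends to $0$. Thus $S(u_T)\psi\to h\psi$ in $\HH$, uniformly for bounded $z$.

Finally, $|u_T|_{2a}\le2|\chi|_{2a}\sum_p|z_p|w_{2a}(\omega_p)$. By Proposition \ref{prop:dyson}, $S(u_T)\psi$ is bounded in $G^\sigma_{2a}(A)$. So is its limit, by lower semicontinuity of the norm. Lemma \ref{lem:elem}(c) concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}
Theorem \ref{thm:leak} applies with a single sector and $I=F=\{1\}$. It steers a unit vector $\psi$ into $e^{i\R}\varphi_1$ as soon as $|\la\psi,\varphi_1\ra|\ge1/2$ and $\|R\psi\|_a$ is small. For (i), apply it to $\psi_0$ and to $\overline{\psi_f}$ in time $T/2$, and use \eqref{reverse}.

For (ii), it suffices in the same way to bring any unit vector $\psi\in G_{2a}^\sigma(A)$ into this set. Let $k\ge2$, and let $j$ be given by (H$_{\rm res}$). The operator $e^{X(\lambda_k-\lambda_j,z)}$ fixes $\varphi_l$ for all $l>k$. It preserves $\operatorname{Span}(\varphi_j,\varphi_k)$ and acts there as a rotation with arbitrary angle and phase. For a suitable $z$, it therefore cancels the $k$-th coordinate of a given vector. Doing this for $k=N,N-1,\dots,2$ sends $\psi$ to a vector
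\[
\beta\varphi_1+\sum_{k>N}\la\psi,\varphi_k\ra\varphi_k .
\]
As $N\to\infty$, the sum tends to $0$ in $G_a^\sigma(A)$ and $|\beta|\to1$. We conclude with Proposition \ref{prop:avg}, since the free evolution changes neither $\|R\psi\|_a$ nor $|\la\psi,\varphi_1\ra|$.\qed

\section{Motions in infinitely many lost directions}\label{sec:ladder}

\subsection{Main result}
We call \eqref{abs} a \emph{ladder system} if it has finitely many sectors and satisfies the following conditions.
\begin{itemize}
\item[$(L_1)$] Each sector is identified, by a map $k\mapsto\nu_k$, with a set $\nu+\N$ or $\nu+\Z$, where $\nu\in\mathbb Q$. There is $L\in\N^*$ such that $\lambda_k=L\nu_k^2$ for all $k$. Within each sector, the $\lambda_k$ are pairwise distinct.
\end{itemize}
We write $k+n$ for the index with coordinate $\nu_k+n$ in the sector of $k$, when it exists.
\begin{itemize}
\item[$(L_2)$] The only nonzero entries of $B$ are $b_k:=\la B\varphi_k,\varphi_{k+1}\ra=\la B\varphi_{k+1},\varphi_k\ra$, and $c\le b_k\le C$.
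\item[$(L_3)$] The maps $k\mapsto(|2\nu_k+1|,b_k)$ and $k\mapsto(\lambda_k,e_k)$ are injective on $\Lambda$, where
\[
e_k:=\sum_{l=k\pm1}\frac{\la B\varphi_k,\varphi_l\ra^2}{\lambda_k-\lambda_l}.
\]
\end{itemize}
Fix $q\in\N^*$ such that all $\nu_k$ lie in $q^{-1}\Z$. Then
\begin{equation}\label{gap}
\lambda_k\in q^{-2}\Z,\qquad\text{and}\qquad|\lambda_k-\lambda_l|\ge q^{-1}(|\nu_k|+|\nu_l|)\quad\text{if }\lambda_k\ne\lambda_l .
\end{equation}
Let $T_0>0$ be any number such that $e^{-iT_0A}=1$.

\begin{thm}\label{thm:ladder}
Consider a ladder system, and let $\sigma\in(1,2)$. Let $I\subset\Lambda$ be finite, and let $\Psi_0,\Psi_f$ be $I$-frames made of vectors of $G^\sigma(A)$. For all $r\in\N$ and $\eta>0$, there are $T\in T_0\N^*$ and a Gevrey control $u$ on $[0,T]$ such that $\|u\|_{C^r}<\eta$ and $U_u(T)\Psi_0=\Psi_f$.
\end{thm}

\subsection{The linear test around a static field}
Let $\gamma\in\C$ with $|\gamma|<\gamma_*:=1/(8q^2\|B\|)$, and restrict all operators to the sector of $k$. On the circle of center $\lambda_k$ and radius $1/(2q^2)$, the resolvents of $A$ and $A_\gamma$ are bounded by $2q^2$ and $8q^2/3$. The corresponding spectral projection $\Pi_k(\gamma)$ of $A_\gamma$ is therefore holomorphic and satisfies $\|\Pi_k(\gamma)-\Pi_k(0)\|\le1/3$. In particular, it has rank one. Hence
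\[
\tilde\phi_k(\gamma):=\frac{\Pi_k(\gamma)\varphi_k}{\la\Pi_k(\gamma)\varphi_k,\varphi_k\ra}
\]
is a holomorphic eigenvector of $A_\gamma$ with $1\le\|\tilde\phi_k\|\le2$. Denote its eigenvalue by $\lambda_k+\delta_k(\gamma)$. The eigenvalue equation reads
\begin{equation}\label{eig}
\delta_k=-\gamma\la B\tilde\phi_k,\varphi_k\ra,\qquad(\lambda_l-\lambda_k-\delta_k)\la\tilde\phi_k,\varphi_l\ra=\gamma\la B\tilde\phi_k,\varphi_l\ra .
\end{equation}
It gives $\delta_k(\gamma)=e_k\gamma^2+O(\gamma^3)$.

For real $\gamma$, the vectors $\phi_k:=\tilde\phi_k/\|\tilde\phi_k\|$ have real coordinates and form an orthonormal basis of $\HH$, and $|\delta_k|\le1/(8q^2)$. By \eqref{eig} with $l=k\pm1$ and by \eqref{gap}, $\delta_k\to0$ as $\lambda_k\to\infty$.

A set of the form $\{k\in\Lambda;\ \lambda_k\le\lambda\}$ will be called a \emph{cut-off}.

\begin{prop}\label{prop:static}
Let $I\subset\Lambda$ be finite and let $\theta\in(1/2,1)$. For almost every $\gamma\in(0,\gamma_*/6)$, and for every large enough cut-off $F$, the pair $(A_\gamma,B)$ with the basis $(\phi_k)$ satisfies $(A_1)$, $(A_2)$ and $(A_3)$.
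\end{prop}

We use two classical facts. The first is the Chu--Vandermonde identity \cite[Corollary 2.2.3]{AAR}. With $(y)_r:=y(y+1)\cdots(y+r-1)$, and provided $(y')_N\ne0$,
\begin{equation}\label{CV}
\sum_{r=0}^N\frac{(-N)_r(y)_r}{r!\,(y')_r}=\frac{(y'-y)_N}{(y')_N}.
\end{equation}
The second is Cartan's estimate \cite[Lecture 11, Theorem 4]{Le96}. Let $g$ be holomorphic near the disc $\{|z|\le2e\rho\}$, with $g(0)=1$ and $|g|\le G$ on this disc. Then, for small $\eps>0$,
\begin{equation}\label{Cartan}
\log|g(z)|\ge-\log(15e^3/\eps)\,\log G
\end{equation}
on $\{|z|\le\rho\}$, outside a family of discs whose radii sum to at most $\eps\rho$.

\begin{proof}[Proof of Proposition \ref{prop:static}]
Condition $(A_1)$ follows from $(L_1)$, \eqref{gap} and $|\delta_k|\le1/(8q^2)$.

\smallskip\noindent\emph{Step 1: The leading term of the couplings.} Fix $j\in I$, write $\nu:=\nu_j$, and let $k=j+n$ with $n\ge2$. The case $k=j-n$ is the same, with $\nu$ replaced by $-\nu$. The function
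\[
f_k(\gamma):=\sum_l\la B\tilde\phi_j,\varphi_l\ra\la\tilde\phi_k,\varphi_l\ra
\]
is holomorphic and bounded by $4\|B\|$ for $|\gamma|<\gamma_*$. For real $\gamma$, one has $|\la B\phi_j,\phi_k\ra|\ge|f_k(\gamma)|/4$.

By \eqref{eig}, $(L_2)$ and induction on $r$, the coefficient of $\gamma^r$ in $\tilde\phi_j$ is supported within distance $r$ of $j$. Its coordinate at $j+r$ is $\prod_{p=1}^rb_{j+p-1}/(\lambda_{j+p}-\lambda_j)$. The analogous statement holds for $\tilde\phi_k$ at $k-r$. Hence $f_k(\gamma)=\gamma^{n-1}g_k(\gamma)$ with $g_k$ holomorphic and
\begin{align*}
g_k(0)&=b_j\cdots b_{k-1}\sum_{r=0}^{n-1}\ \prod_{p=1}^r\frac1{\lambda_{j+p}-\lambda_j}\prod_{p=r+1}^{n-1}\frac1{\lambda_{j+p}-\lambda_k}\\
&=\frac{b_j\cdots b_{k-1}}{\prod_{p=1}^{n-1}(\lambda_{j+p}-\lambda_k)}\sum_{r=0}^{n-1}\ \prod_{p=1}^r\frac{(p-n)(2\nu+n+p)}{p\,(2\nu+p)} .
\end{align*}
No denominator vanishes, by $(L_1)$. The last sum is \eqref{CV} with $N=n-1$, $y=2\nu+n+1$ and $y'=2\nu+1$. It equals $(-1)^{n-1}n!/(2\nu+1)_{n-1}$. Therefore
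\begin{equation}\label{lead}
|g_k(0)|=\frac{n\,b_j\cdots b_{k-1}}{L^{n-1}\,|(2\nu+1)_{n-1}\,(2\nu+n+1)_{n-1}|}\ge e^{-Cn\log n}.
\end{equation}

\smallskip\noindent\emph{Step 2: Proof of $(A_2)$.} By the maximum principle, $|g_k|\le4\|B\|\gamma_*^{1-n}$. Apply \eqref{Cartan} to $g_k/g_k(0)$, with $\rho=\gamma_*/6$ and $\eps=n^{-2}$. By \eqref{lead}, for large $n$ we have $|g_k(\gamma)|\ge e^{-Cn\log^2n}$ on $(0,\gamma_*/6)$, outside a set of measure $O(n^{-2})$. By the Borel--Cantelli lemma, for almost every $\gamma$ and all large $n$,
\[
|\la B\phi_j,\phi_k\ra|\ge\tfrac14\gamma^{n-1}e^{-Cn\log^2n}.
\]
Since $I$ is finite, $\lambda_k\sim Ln^2$ and $\theta>1/2$, this gives $(A_2)$ for large $F$.

\smallskip\noindent\emph{Step 3: No $\delta_j$ vanishes identically.} Let $\gamma\in\R$, and let $(y_k)$ and $(\tilde y_k)$ be the coordinates of two eigenvectors of $A_\gamma$, in one sector and with the same eigenvalue. The Wronskian $b_k(y_k\tilde y_{k+1}-y_{k+1}\tilde y_k)$ is independent of $k$ and tends to $0$. So the two vectors are proportional.

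The eigenvalues in a sector are thus simple for all $\gamma\in\R$. Ranked in increasing order, they are real analytic functions on $\R$. Each of them tends to $-\infty$ as $\gamma\to+\infty$, by the min-max principle. Indeed, $B$ is positive definite on the span of any finite number of vectors $\varphi_{k+3p}+\varphi_{k+3p+1}$, $p\in\N$. Hence no eigenvalue is constant near $\gamma=0$.

\smallskip\noindent\emph{Step 4: Proof of $(A_3)$.} Consider the finitely many functions $\delta_j$ and $\delta_j-\delta_{j'}$, where $j\in I$, $j'\ne j$ and $\lambda_{j'}=\lambda_j$. By Step 3 and $(L_3)$, none of them vanishes identically. After discarding countably many values of $\gamma$, there is $c_0>0$ such that they all have modulus at least $4c_0$ at $\gamma$.

Choose a finite set $F_0\supset I$ outside which $|\delta_k(\gamma)|\le c_0$. By \eqref{gap}, if the cut-off $F\supset F_0$ is large, then two distinct eigenvalues of $A$ with indices outside $F$ differ by more than $\max_{F_0}\lambda_k$.

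Let $(j,k)$ be marked, and let $(j',k')$ be another transition. For $A_\gamma$, the difference of their frequencies is
\[
\Delta_0+(\delta_k-\delta_{k'})-(\delta_j-\delta_{j'}),\qquad\Delta_0:=(\lambda_k-\lambda_{k'})-(\lambda_j-\lambda_{j'})\in q^{-2}\Z .
\]
There are three cases.
\begin{itemize}
\item If $\Delta_0\ne0$, its modulus is at least $1/(2q^2)$.
\item If $\Delta_0=0$ and $j'\notin F_0$, its modulus is at least $|\delta_j|-3c_0\ge c_0$.
\item If $\Delta_0=0$ and $j'\in F_0$, the choice of $F$ forces $\lambda_k=\lambda_{k'}$ and $\lambda_j=\lambda_{j'}$. Then $j'\ne j$, since otherwise $k$ and $k'$ would lie in the same sector and coincide. So the modulus is at least $|\delta_j-\delta_{j'}|-2c_0\ge2c_0$.
\end{itemize}
This proves $(A_3)$.
\end{proof}

\subsection{Motions along the low modes}
Given a set $\mathcal X$ of matrices, a \emph{word} is a finite product of factors $e^{sX}$ with $s\in\R$ and $X\in\mathcal X$. We recall a standard fact.

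\begin{lem}\label{lem:words}
Let $K$ be a connected matrix Lie group whose Lie algebra is generated by $\mathcal X$. Then there are words $g_p$ and elements $X_p\in\mathcal X$ such that $h(y):=\prod_{p=1}^{\dim K}g_pe^{y_pX_p}g_p^{-1}$ is a local diffeomorphism at $y=0$. Every element of $K$ is a word.
\end{lem}

\begin{proof}
Consider the span of the matrices $gXg^{-1}$, where $g$ is a word and $X\in\mathcal X$. It is stable under conjugation by words, hence under brackets with $\mathcal X$. So it is the whole Lie algebra, and we extract a basis $(g_pX_pg_p^{-1})$. The words then form an open subgroup of $K$, which must be $K$.
\end{proof}

For a cut-off $F$, let $K_F$ be the product, over the sectors $\Sigma$, of the groups $SU(E_{F\cap\Sigma})$. It acts as the identity on $E_F^\perp$. An \emph{edge} is a pair $\{k,k+1\}$, and its frequency is $|\lambda_{k+1}-\lambda_k|=L|2\nu_k+1|>0$.

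\begin{lem}\label{lem:Lie}
The operators $X(\omega,z)$, where $z\in\C$ and $\omega$ is the frequency of an edge contained in $F$, generate the Lie algebra of $K_F$.
\end{lem}

\begin{proof}
The frequency of an edge determines its two eigenvalues. So all edges with such a frequency $\omega$ are contained in $F$, and they lie in different sectors. Summing over these edges,
\[
X(\omega,1)=\sum b_kX_k,\qquad X(\omega,i)=\sum b_kY_k,
\]
where $X_k$ and $Y_k$ are the two standard off-diagonal generators of $\mathfrak{su}(E_{\{k,k+1\}})$. They satisfy $[Y_k,[Y_k,X_k]]=-4X_k$. Hence the generated algebra contains $\sum b_k^{2p+1}X_k$ for all $p\in\N$. By $(L_3)$, the numbers $b_k>0$ in this sum are distinct. A Vandermonde argument isolates each $X_k$, and likewise each $Y_k$. Since $F\cap\Sigma$ consists of consecutive indices, these matrices generate $\mathfrak{su}(E_{F\cap\Sigma})$.
\end{proof}

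\subsection{Proof of Theorem \ref{thm:ladder}}
Choose $\theta\in(1/2,1/\sigma)$. Take $\gamma$ and $F\supset I$ as in Proposition \ref{prop:static}, with $\gamma$ as small as we wish. We may assume that $F\setminus I$ meets every sector. Let $\Psi$ be an $I$-frame with $\|\Psi\|_{2a}<\infty$ for some $a>0$. We first steer $\Psi$ exactly to the real frame $\Phi:=(\phi_j(\gamma))_{j\in I}$.

\smallskip\noindent\emph{Step 1: Switching the static field on.} Let $\varrho(s):=\int_0^s\chi$. For $T\ge1$, let $W_T$ be the propagator on $[0,T]$ for the control $\gamma\varrho(t/T)$. By Proposition \ref{prop:propag}, for every $a'>0$,
\begin{equation}\label{ramp}
\|W_T\psi\|_{a',A_\gamma}\le\exp\big(a'\gamma\|B\|\,|\chi|_{a'}\big)\|\psi\|_{a',A}.
\end{equation}
By the adiabatic theorem \cite{K50}, $W_T\varphi_k$ is within $O(1/T)$ of $e^{i\R}\phi_k(\gamma)$. Let us recall why. Write $H(s):=A_{\gamma\varrho(s)}$, and let $\phi(s):=\phi_k(\gamma\varrho(s))$, with eigenvalue $\lambda(s)$. As $\phi$ is real and normalized, $\phi'\perp\phi$. So $\zeta:=(H-\lambda)^{-1}\phi'\in\phi^\perp$ is well defined and smooth in the sector of $k$. Then $e^{-iT\int_0^{t/T}\lambda}(\phi+iT^{-1}\zeta)(t/T)$ solves the equation up to a source of size $O(T^{-2})$, which proves the claim.

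Along a sequence $T\to\infty$ in $T_0\N$, the phases converge for all $k\in F$. Along this sequence, by \eqref{ramp} and Lemma \ref{lem:elem}(c),
\begin{equation}\label{J}
e^{-iT_0A_\gamma}W_T\varphi_k\longrightarrow\mathcal J\varphi_k:=e^{i\vartheta_k}\phi_k(\gamma)\quad\text{in }G_a^\sigma(A_\gamma),\qquad k\in F .
\end{equation}
This defines a unitary map $\mathcal J$ from $E_F$ onto $E_F^\gamma:=\operatorname{Span}(\phi_k(\gamma);\ k\in F)$.

\smallskip\noindent\emph{Step 2: A chart.} Let $\mathcal M$ be the compact manifold of $I$-frames contained in $E_F$. Since $F\setminus I$ meets every sector, $K_F$ acts transitively on $\mathcal M$. Set $Y_0:=\mathcal J^{-1}\Phi\in\mathcal M$, and note that $M(Y_0)$ is unitary. Let $h(y)$ be given by Lemmas \ref{lem:words} and \ref{lem:Lie} for $K_F$. The map $Y(y):=h(y)Y_0$ is a submersion at $0$.

After restricting $y$ to a subspace, $Y$ is a diffeomorphism from a neighborhood of a small closed ball $\mathcal B$, centered at $0$, onto an open subset of $\mathcal M$. We take $\mathcal B$ so small that $\|M(Y(y))^{-1}\|\le3/2$ on $\mathcal B$. From now on, $\eps>0$ is a small parameter, and the constants $C$ do not depend on it.

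\smallskip\noindent\emph{Step 3: Steering $\Psi$ almost to $Y(y)$.} Let $F'\supset F$ be a large cut-off, and let $N:=(\Psi^*P_{F'}\Psi)^{1/2}$. This matrix is block diagonal and tends to the identity as $F'$ increases. So $P_{F'}\Psi N^{-1}$ is an $I$-frame contained in $E_{F'}$, and some $h_0\in K_{F'}$ maps it to $Y_0$. Then
\[
h_0\Psi=Y_0N+(1-P_{F'})\Psi ,
\]
which tends to $Y_0$ for $\|\cdot\|_a$ as $F'$ increases. The elements of $K_F$ are uniformly bounded on $G_a^\sigma(A)$. We may thus fix $F'$ such that $\|h(y)h_0\Psi-Y(y)\|_a\le\eps$ on $\mathcal B$.

By Lemmas \ref{lem:words} and \ref{lem:Lie}, $h(y)h_0$ is a product of a fixed number of factors $e^{X(\omega_p,z_p(y))}$, with $z_p$ continuous. Apply Proposition \ref{prop:avg} with a large pulse duration in $T_0\N$, so that the propagator equals $S$. This steers $\Psi$ to a frame $\Psi^1(y)$ with
\[
\|\Psi^1(y)-Y(y)\|_a\le2\eps,\qquad y\in\mathcal B .
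\]
By Proposition \ref{prop:dyson}, $\Psi^1$ is continuous in $y$ for $\|\cdot\|_a$.

\smallskip\noindent\emph{Step 4: Removing the leakage.} Set $\Psi^2(y):=W_T\Psi^1(y)$, with $T$ large in the sequence of Step 1. By \eqref{ramp} and \eqref{J}, $\Psi^2$ is continuous for $\|\cdot\|_{a,A_\gamma}$, and
\[
\|\Psi^2(y)-e^{iT_0A_\gamma}\mathcal JY(y)\|_{a,A_\gamma}\le C\eps .
\]
The frame $e^{iT_0A_\gamma}\mathcal JY(y)$ is contained in $E_F^\gamma$. Its matrix $M$, computed in the basis $(\phi_k)$, is $M(Y(y))$ multiplied by a diagonal unitary matrix. For small $\eps$, Theorem \ref{thm:leak} therefore applies to $\Psi^2(y)$, for the pair $(A_\gamma,B)$ and the time $T_0$.

It yields a control $v_y$, continuous in $y$, with $|v_y|_{a/2}\le C\eps$. The control $\gamma+v_y$ steers $\Psi^2(y)$ to an $I$-frame $\Psi^3(y)$ contained in $E_F^\gamma$, and $\|\Psi^3(y)-\mathcal JY(y)\|\le C\eps$.

\smallskip\noindent\emph{Step 5: Steering $\Psi$ exactly to $\Phi$.} The map $\Theta:=\mathcal J^{-1}\Psi^3:\mathcal B\to\mathcal M$ is continuous and $C\eps$-close to $Y$. For small $\eps$, the map $y\mapsto y-Y^{-1}(\Theta(y))$ is well defined and sends $\mathcal B$ into itself. By Brouwer's theorem, it has a fixed point $y$. There $\Theta(y)=Y_0$, that is, $\Psi^3(y)=\Phi$.

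\smallskip\noindent\emph{Conclusion.} Apply Steps 1 to 5 to $\Psi_0$ and to $\overline{\Psi_f}$. Since $\overline\Phi=\Phi$, the second control, reversed in time, steers $\Phi$ to $\Psi_f$ by \eqref{reverse}. At the junction, both controls equal $\gamma$ and all their derivatives vanish. Their concatenation $u$ is thus smooth and satisfies $|u|_{a/2}<\infty$. Its duration lies in $T_0\N^*$.

In $C^r$, the pulses are arbitrarily small, the ramps are bounded by $\gamma\|\varrho\|_{C^r}$, and the plateaus by $\gamma+C\eps$. Choosing $\gamma$ small, and then $\eps$ small, gives $\|u\|_{C^r}<\eta$.\qed

\section{Exact controllability on spheres and tori}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:main}(i): the sphere}
Let $\PP_N$ be the space of polynomials of degree at most $N$ on $\Sp^d$. It suffices to realize every unitary operator of $\PP_N$, for every $N$.

\smallskip\noindent\emph{Step 1: A field of fixed direction gives a ladder system.} Fix $\mathbf e\in\Sp^d$ and use controls $u(t)\mathbf e$ with $u$ scalar. Write $x=z\mathbf e+\sqrt{1-z^2}\,y$ with $y\in\Sp^{d-1}$. For $m\in\N$, set $\alpha_m:=m+\frac{d-1}2$ and $\kappa_m:=\alpha_m(\alpha_m-1)$. The sequence $(\kappa_m)$ is strictly increasing.

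An orthogonal basis of spherical harmonics is given by
\[
C_{\ell-m}^{\alpha_m}(z)\,(1-z^2)^{m/2}\,Y(y),\qquad 0\le m\le\ell .
\]
Here $C_n^\alpha$ are the Gegenbauer polynomials, and $Y$ runs through an orthonormal basis of the harmonics of degree $m$ on $\Sp^{d-1}$ \cite[Chapters 6 and 9]{AAR}. The eigenvalue of $-\Delta$ is $\nu^2-(d-1)^2/4$, where $\nu:=\ell+\frac{d-1}2\in\alpha_m+\N$. Multiplication by $z$ preserves $m$ and $Y$. By the three-term recurrence, it only couples consecutive values of $\nu$. After normalization, the coefficient between $\nu$ and $\nu+1$ is $b_m(\nu)>0$, with
\[
b_m(\nu)^2=\frac{(\nu-\alpha_m+1)(\nu+\alpha_m)}{4\nu(\nu+1)}=\frac14\Big(1-\frac{\kappa_m}{\nu(\nu+1)}\Big).
\]

Take one sector for each $m\le N$, with $\lambda=\nu^2$. Conditions $(L_1)$ and $(L_2)$ hold. For $(L_3)$, we only have to compare two different sectors at a common value of $\nu$, and then $\nu\ge3/2$. The numbers $b_m(\nu)$ are distinct. Moreover,
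\[
e_k=\frac{b_m(\nu-1)^2}{2\nu-1}-\frac{b_m(\nu)^2}{2\nu+1}.
\]
This also holds at the bottom $\nu=\alpha_m$ of a sector, where the formula for $b_m(\nu-1)$ gives $0$. So $e_k$ is an affine function of $\kappa_m$, with slope
\[
-\frac1{4\nu}\Big(\frac1{(\nu-1)(2\nu-1)}-\frac1{(\nu+1)(2\nu+1)}\Big)\ne0 .
\]
Hence $(L_3)$ holds. We take $T_0=8\pi$, so that the constant $(d-1)^2/4$ has no effect at times in $T_0\N$.

Let $Z_{\mathbf e}\subset\PP_N$ be the space of polynomials in $\mathbf e\cdot x$ of degree at most $N$. It corresponds to $m=0$. Apply Theorem \ref{thm:ladder} with $I=\{(\ell,m);\ m\le\ell\le N\}$. We prescribe an arbitrary unitary map on the levels with $m=0$, and the identity on the others. The dynamics does not depend on $Y$. We thus realize every unitary operator of $\PP_N$ which is the identity on the orthogonal complement of $Z_{\mathbf e}$.

\smallskip\noindent\emph{Step 2: Changing the direction.} Let $\mathbf 1$ be the normalized constant function, which belongs to every $Z_{\mathbf e}$. The Lie algebra generated by all the $\mathfrak u(Z_{\mathbf e})$ contains the operator
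\[
\psi\longmapsto\la\psi,\mathbf 1\ra f-\la\psi,f\ra\mathbf 1
\]
for every $f\in\sum_{\mathbf e}Z_{\mathbf e}$. Powers of linear forms span the polynomials, so this sum is $\PP_N$. These operators generate $\mathfrak u(\PP_N)$. By Lemma \ref{lem:words}, every unitary operator of $\PP_N$ is a finite product of operators realized in Step 1. It remains to concatenate the controls, which does not increase their $C^r$ norm.\qed

\subsection{Travelling potentials on the torus, and proof of Theorem \ref{thm:1d}}\label{sec:travel}
Fix $\xi\in\KK$ and set $L:=|\xi|^2$. In \eqref{torus}, take $u_\xi=u\cos(t/2)$ and $\tilde u_\xi=-u\sin(t/2)$, with all other controls equal to zero. The potential is then $u(t)\cos(\xi\cdot x+t/2)$. Write
\[
\psi(t,x)=\sum_{p\in\Z^d}c_p(t)e^{-it\beta_p}e^{ip\cdot x},\qquad\beta_p:=|p|^2-\frac{(p\cdot\xi+1/4)^2}L .
\]
Since $\beta_{p+\xi}-\beta_p=-1/2$, the equation becomes
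\begin{equation}\label{lines}
ic_p'=\frac{(p\cdot\xi+1/4)^2}L\,c_p-\frac u2\,(c_{p+\xi}+c_{p-\xi}).
\end{equation}

Consider the system indexed by $k\in\Z$, whose sectors are the classes modulo $L$, with $\nu_k=(k+1/4)/L$, $\lambda_k=L\nu_k^2$ and $b_k=1/2$. The maps $k\mapsto|4k+1|$ and $k\mapsto|4k+1+2L|$ are injective on $\Z$. Hence so are $k\mapsto\lambda_k$ and $k\mapsto|2\nu_k+1|$, and this is a ladder system. On each line $p+\Z\xi$, equation \eqref{lines} is a copy of one of its sectors, through $k=p\cdot\xi$. We take $T_0=32\pi L$. Then the $c_p(T)$ are the Fourier coefficients of $\psi(T)$ whenever $T\in T_0\N$.

\begin{proof}[Proof of Theorem \ref{thm:1d}]
For the planar rotor, $L=1$ and \eqref{lines} is a ladder system with one sector. Its space of Gevrey vectors is $G^\sigma$, by Lemma \ref{lem:elem}. System \eqref{well} with $\mu=\cos x$ is also a ladder system with one sector, where $\varphi_k=\sqrt{2/\pi}\sin(kx)$, $\nu_k=k\ge1$ and $b_k=1/2$. In both cases, Theorem \ref{thm:ladder} gives exact controllability on $G^\sigma$. Conversely, Gevrey controls map $G^\sigma$ into itself, by Proposition \ref{prop:propag} and the comment following its proof.
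\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii): the torus}
Assume (H$_{\rm sat}$), and fix $r$ and $\eta$. Let $\Gamma$ be the set of linear isometries of $\PP$ which agree, on each finite-dimensional subspace, with the propagator of some Gevrey control of $C^r$ norm less than $\eta$. This set is stable under composition. It contains every isometry of $\PP$ which agrees with some element of $\Gamma$ on each finite-dimensional subspace.

For $p\in\Z^d$, $\xi\in\KK$ and $z\in\C$, let $\mathcal R_{p,\xi}(z)$ act as
$\exp\left(\begin{smallmatrix}0&-\bar z\\ z&0\end{smallmatrix}\right)$
on the span of $e^{ip\cdot x}$ and $e^{i(p+\xi)\cdot x}$, and as the identity on the other modes. By Section \ref{sec:travel} and Theorem \ref{thm:ladder}, $\Gamma$ contains
\begin{itemize}
\item the Fourier multipliers with values $\pm1$ which depend only on $p\cdot\xi$;
\item the operators $\mathcal R^k_\xi(z):=\prod_{p\cdot\xi=k}\mathcal R_{p,\xi}(z)$, whose factors act on disjoint pairs of modes.
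\end{itemize}

\smallskip\noindent\emph{Step 1: Selecting fewer pairs.} For $\KK'\subset\KK$, set $\Xi(p):=(p\cdot\xi')_{\xi'\in\KK'}$. Say that $\KK'$ is \emph{resolved} if $\Gamma$ contains all Fourier multipliers with values $\pm1$ which depend only on $\Xi(p)$. Singletons are resolved.

Let $\KK'$ be resolved, let $\xi\in\KK$ satisfy $\Xi(\xi)\ne0$, and let $p_0\in\Z^d$. Let $D\in\Gamma$ be the multiplier equal to $-1$ when $\Xi(p)\in\Xi(p_0)+\N^*\Xi(\xi)$, and to $1$ otherwise. It takes opposite values at $p$ and $p+\xi$ exactly when $\Xi(p)=\Xi(p_0)$. Conjugation by $D$ reverses the rotation on these pairs and leaves the others unchanged. With $k=p_0\cdot\xi$, we obtain
\begin{equation}\label{select}
\mathcal R_\xi^k(z/2)\,D\,\mathcal R_\xi^k(-z/2)\,D=\prod_{p\cdot\xi=k,\ \Xi(p)=\Xi(p_0)}\mathcal R_{p,\xi}(z)\ \in\ \Gamma .
\end{equation}

\smallskip\noindent\emph{Step 2: The set $\KK$ is resolved.} Call \emph{fibers} the level sets of $p\mapsto(\Xi(p),p\cdot\xi)$. For $z=\pi$, the operator \eqref{select} changes the sign on the fibers through $p_0$ and $p_0+\xi$, and nowhere else. Multiply the operators obtained from $p_0,p_0+\xi,\dots,p_0+(n-1)\xi$. The product changes the sign on the fibers through $p_0$ and $p_0+n\xi$ only. For large $n$, the second fiber misses any given finite set.

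Hence $\Gamma$ contains the sign change on each single fiber, and $\KK'\cup\{\xi\}$ is resolved. By (H$_{\rm sat}$), if $\emptyset\ne\KK'\ne\KK$, some $\xi\in\KK\setminus\KK'$ satisfies $\Xi(\xi)\ne0$. So $\KK$ is resolved.

\smallskip\noindent\emph{Step 3: Conclusion.} For $\KK'=\KK$, the map $\Xi$ is injective. Then \eqref{select} shows that $\Gamma$ contains every $\mathcal R_{p,\xi}(z)$. Consider two orthonormal families of $n$ trigonometric polynomials. As $\KK$ generates $\Z^d$, their frequencies lie in a finite set $F$, with more than $n$ elements, which is connected by steps in $\pm\KK$. By Lemma \ref{lem:words}, the rotations on the edges of $F$ generate $SU(E_F)$. This group maps the first family to the second.

\smallskip\noindent\emph{Step 4: Necessity.} Start from a constant state. The Fourier support of the solution stays in the subgroup generated by $\KK$, so this subgroup must be $\Z^d$.

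Suppose next that $\KK=\KK_1\cup\KK_2$, with $\KK_1$ and $\KK_2$ nonempty and mutually orthogonal. Then the solution is a product $\psi_1\psi_2$, where $\psi_m$ solves \eqref{torus} with $\KK_m$ in place of $\KK$ and has Fourier support in the subgroup generated by $\KK_m$. For $\xi_1\in\KK_1$ and $\xi_2\in\KK_2$, the Fourier coefficients of the solution thus satisfy $c_0c_{\xi_1+\xi_2}=c_{\xi_1}c_{\xi_2}$. So no normalized multiple of $1+e^{i(\xi_1+\xi_2)\cdot x}$ can be reached.\qed

\appendix
\section{Dipolar moments satisfying the hypotheses of Theorem \ref{thm:lin}}\label{app}

\begin{prop}
Consider \eqref{well}, and let $\theta\in(1/2,1)$. Then {\rm(H$_{\rm spec}$)}, {\rm(H$_{\rm lin}$)} and {\rm(H$_{\rm res}$)} hold for $\mu_*(x):=e^{\cos x}$. They also hold for $\mu_0+s\mu_*$, for every $\mu_0\in L^\infty((0,\pi),\R)$ and almost every $s\in\R$.
\end{prop}

\begin{proof}
Here $\lambda_k=k^2$, so (H$_{\rm spec}$) holds. The numbers
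\[
I_n:=\frac1\pi\int_0^\pi e^{\cos x}\cos(nx)\,dx=\sum_{p\ge0}\frac{2^{-n-2p}}{p!\,(n+p)!}
\]
satisfy $I_n\ge2^{-n}/n!$ and $I_{n+1}\le I_n/2$. For $j<k$, we get
\[
\la\mu_*\varphi_j,\varphi_k\ra=I_{k-j}-I_{k+j}\ge I_{k-j}/2>0 .
\]
This proves (H$_{\rm lin}$) for $\mu_*$.

For (H$_{\rm res}$), take $j=k-1$. Any other pair with $k'^2-j'^2=2k-1$ has $k'-j'\ge3$. Then $3k'<2k-1$, and so $j'<k'<k-1$.

Now let $\mu=\mu_0+s\mu_*$. The set of $s$ for which $|\la\mu\varphi_1,\varphi_k\ra|<k^{-2}\la\mu_*\varphi_1,\varphi_k\ra$ is an interval of length $2k^{-2}$. Almost every $s$ belongs to finitely many of these intervals. It remains to discard the countably many $s$ for which some $\la\mu\varphi_j,\varphi_k\ra$ with $j<k$ vanishes.
\end{proof}

\end{document}
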